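# The law of the number of disjoint crossings of an annulus in critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$, we determine the scaling limit of the probability that critical site percolation on the triangular lattice has $k$ disjoint black crossings of an annulus. This was known for $k=1,2$. The answer is expressed through one quadratic variational problem with elementary kernels, and it determines every monochromatic arm exponent. The proof iterates the conformal welding of the SLE bubble and identifies the absence of short cuts with an orthogonal projection.

## 1. Introduction

Colour the sites of the triangular lattice of mesh $\delta$ black or white, independently with probability $1/2$. Let $N_\delta(A)$ be the maximal number of vertex-disjoint black crossings of an annulus $A$. For the annulus $A_\tau=\{1<|z|<e^{2\pi\tau}\}$ of modulus $\tau$, put
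$$p_k(\tau)=\lim_{\delta\to0}\mathbb P[N_\delta(A_\tau)\ge k].$$
Beffara and Nolin [BN] showed that $p_k(\tau)=e^{-2\pi\xi_k\tau+o(\tau)}$, where the monochromatic $k$-arm exponent $\xi_k$ satisfies
$$\frac{k^2-1}{12}<\xi_k<\frac{(k+1)^2-1}{12}.\tag{1.1}$$

### 1.1 Previous results

- Lawler, Schramm and Werner [LSW] proved $\xi_1=5/48$.
- Nolin, Qian, Sun and Zhuang [NQSZ] computed $\xi_2$, using Wu's conformal welding of the SLE bubble [Wu]. Miller and Werner [MW] gave a second derivation.
- Sun, Xu and Zhuang [SXZ] computed $p_1$, confirming a prediction of Cardy, and $p_2$. In [SXZ, §1.3] they raise the problem of finding the exponents and the crossing probabilities for $k\ge3$.
- Cai [Cai] determined $\xi_3=0.76928375\ldots$ as the spectral threshold of a family of integral operators. He also states a spectral characterization of $\xi_k$ for $k\ge4$, whose proof is sketched in a supplementary note. These theorems concern the decay rate as $\tau\to\infty$.

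To my knowledge, no formula for $p_k$ was known for any $k\ge3$.

### 1.2 The result

A *word* is a finite sequence of positive numbers. For $\sigma\in\mathbb R$, let $\mathcal T_k(\sigma)$ be the space of bounded measurable complex functions $\psi$ on nonempty words such that:

- $\psi$ is invariant under cyclic rotation, and $\psi(sx)=s^{-i\sigma}\psi(x)$ for $s>0$;
- $\psi$ vanishes on words of length at least $k$, and also when $\max_i x_i/\min_i x_i$ is large enough.

For $x,t\in(0,\infty)^j$ define
$$\Phi_j[\psi](x;t)=\sum_{n_1,\dots,n_j\ge0}\int\psi(x_1,y^1,x_2,y^2,\dots,x_j,y^j)\prod_{i=1}^j\prod_{l=1}^{n_i}\frac{dy^i_l}{y^i_l+t_i},\tag{1.2}$$
where $y^i$ ranges over words of length $n_i$. The sum is finite. With $t_1=1$ and $x_{j+1}=x_1$, put
$$E(\psi)=\sum_{j=1}^{k-1}\frac1j\int|\Phi_j[\psi](x;t)|^2\prod_{i=1}^j\frac{(t_i/x_i)^{2/3}}{(x_i+t_i)(x_{i+1}+t_i)}\;dx_1\cdots dx_j\,dt_2\cdots dt_j,$$
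$$\Lambda(\psi)=\int_0^\infty\frac{\Phi_1[\psi](x;1)}{(1+x)^2}\,dx,\qquad R_k(\sigma)=\frac{\sinh\pi\sigma}{\pi\sigma}\,\sup_{0\ne\psi\in\mathcal T_k(\sigma)}\frac{|\Lambda(\psi)|^2}{E(\psi)}.$$
We set $R_1=0$. Let $\eta$ be the Dedekind eta function.

**Theorem 1.** For every $k\ge1$ and almost every $\sigma\in\mathbb R$,
$$\int_0^\infty e^{-\frac{3\pi}2\sigma^2\tau}\,\eta(2i\tau)\,p_k(\tau)\,d\tau=\frac{2\sinh(\pi\sigma/2)}{\sqrt3\,\sigma}\cdot\frac{1-R_k(\sigma)}{2\cosh\pi\sigma+R_k(\sigma)}.\tag{1.3}$$

The function $p_k$ is continuous, so (1.3) determines it. This gives the limiting law of $N_\delta(A_\tau)$ at every modulus. It also shows that $R_k$ agrees almost everywhere with an analytic function, which we use in the next statement.

**Corollary 2.** For every $k\ge1$ we have $\xi_k=(9s_k^2-1)/12$, where $s_k$ is the first positive root outside $\frac23\mathbb Z$ of
$$2\cos\pi s+R_k(is)=0.\tag{1.4}$$
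Here $R_k(is)$ is continued meromorphically along $[0,s_k)$, and its value at $s_k$ is the limit from the left.

Theorem 1 is new for every $k\ge3$. For $k\geq4$, Corollary 2 gives a characterization of $\xi_k$ that differs from Cai's and is proved in full. For $k\ge3$, computing $R_k$ is an explicit linear problem in $k-2$ variables. I do not claim an elementary closed form for it.

**The case $k=2$.** Here $\psi(x)=x^{-i\sigma}$, so $\Lambda=\pi\sigma/\sinh\pi\sigma$ and $E=4\pi/(3\sqrt3)$. Hence
$$R_2(\sigma)=\frac{3\sqrt3\,\sigma}{4\sinh\pi\sigma}.$$
Equation (1.4) becomes $\sin2\pi s+\frac{3\sqrt3}4s=0$, the equation of [NQSZ]. The residues of (1.3) are the coefficients of the series for $p_2$ in [SXZ].

**The case $k=3$.** The unknowns are a number $\alpha$ and an even function $g$ on $\mathbb R$. We have
$$\Phi_1(x;1)=\alpha x^{-i\sigma}+\int_0^\infty\frac{(xy)^{-i\sigma/2}g(\log\frac xy)}{1+y}\,dy,$$
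$$E=\int_0^\infty\frac{|\Phi_1(x;1)|^2}{x^{2/3}(1+x)^2}\,dx+\frac{2\pi^2}3\int_{\mathbb R}|g(w)|^2\,\frac{\sinh^2(w/3)}{\sinh^2(w/2)}\,dw.$$

### 1.3 Method

The key idea of [Wu] is that a loop rooted at a boundary point cuts a quantum disk into a two-pointed disk and a one-pointed disk. Exact laws of quantum lengths then give conformal information.

We apply this welding repeatedly, at the points where percolation loops touch. This gives a product formula for every finite connected pattern of touching loops (§5). By Menger's theorem, $k$ disjoint crossings exist exactly when no cycle of fewer than $k$ touching loops separates the two boundaries. The expected number of pairs of cycles turns out to be a sum of squares. Excluding short separating cycles is then an orthogonal projection (§6).

The passage from quantum lengths to the modulus follows [ARS, SXZ]. The projection was suggested by the description of $n$-particle irreducible diagrams through Euclidean $n$-particle subspaces in constructive field theory [GJ]. Cutting along an extremal shortest cycle is a standard device in map enumeration. The variables $x,t$ play the role of the eigenvalues in Kostov's matrix models for loop gases.

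## 2. Known results used

We use probabilistic language for $\sigma$-finite measures. To *count* an object means to sum over all its occurrences before integrating.

### 2.1 Percolation and CLE$_6$

Each interface loop has a black side and a white side. The complementary components on its black side are its *beads*. A *contact* is a point where two strands, of one loop or of two loops, touch with their black sides facing each other.

**(P1)** [CN, GMQ] The interfaces converge to the whole-plane nested CLE$_6$, which is Möbius invariant. There are no triple points, and beads are Jordan domains. The number of interfaces of diameter above $\varepsilon$ meeting a bounded set has exponential tails, uniformly in $\delta$.

Given a counted loop, on the sphere or in a Jordan domain, its complementary components contain independent copies of CLE$_6$. In a Jordan domain, the loops that avoid the boundary have the law of the whole-plane loops contained in that domain.

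**(P2)** Couple the interfaces so that they converge almost surely. With probability tending to one, each contact between macroscopic strands is approximated by a black site adjacent to both lattice strands. The boundaries of the lattice beads converge to those of the beads. These are the standard consequences of the six-arm bound; see [CN], [BN, §4] and [NQSZ, Lemma 2.3].

**(P3)** [Wer], [ACSW, Theorems 1.1 and 1.2] The intensity of the outer boundaries of the loops is a multiple of Werner's conformally invariant SLE$_{8/3}$ loop measure.

Two loops $\omega,\omega'$ *face each other* if $\omega'\subset\overline\beta$ and $\omega\subset\overline{\beta'}$ for beads $\beta$ of $\omega$ and $\beta'$ of $\omega'$. They belong to the same *gasket* if, in addition, no third loop separates them. Thus a gasket is the set of loops bordering one black cluster.

Regard the loops of a gasket as vertices and their contacts as edges. Every finite subgraph is embedded in the sphere, the edges at a vertex being ordered along the loop. Cycles are always simple, and may have length 1 or 2.

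For facing loops in the same gasket, let $N(\omega,\omega')$ be the least length of a cycle that avoids these two vertices and separates them. Put $N=0$ for facing loops in different gaskets. If $\omega$ and $\omega'$ touch, then $N=\infty$, because there are no triple points.

### 2.2 Liouville quantum gravity

Take $\gamma=\sqrt{8/3}$ and put
$$b=\frac{\gamma^2}4=\frac23,\qquad W(\ell)=\Gamma(1+b)\,\ell^{-1-b}=\int_0^\infty e^{-t\ell}\,t^b\,dt.$$

A generalized quantum disk is a tree of ordinary quantum disks, its beads, joined at the self-contacts of its boundary. We write $L$ for generalized boundary length and $a$ for ordinary quantum length.

Let $\mathsf D_\ell$ be the law of the generalized disk with $L=\ell$, with an independent CLE$_6$ in each bead. Put
$$\mathsf U=\int_0^\infty\mathsf D_\ell\,W(\ell)\,\frac{d\ell}\ell.$$
Let $\mathsf U_n$ be obtained by marking $n$ cyclically ordered boundary points according to generalized length. Its arc lengths have density $W(\ell_1+\dots+\ell_n)$.

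**(Q1)** [DMS, MSW, AHSY] Up to a constant, $\mathsf U_2$ is the forested thin disk of weight $\gamma^2-2$. That is, one samples $T$ from Lebesgue measure on $(0,\infty)$, concatenates a Poisson process of two-pointed quantum disks indexed by $[0,T]$, and attaches independent forests to both sides. We choose the unit of $T$ so that the constant is 1.

Foresting turns quantum length $a$ into generalized length $Y_a$, where $Y$ is a $b$-stable subordinator. The measure $\mathsf U$ with a counted bead is a multiple of the quantum disk measure $\mathrm{QD}$ with an independent forest attached.

**(Q2)** [ACSW, Theorems 1.1 and 3.3] Let $\mathsf M$ be the quantum sphere with an independent CLE$_6$, suitably normalized. The black side of a counted loop has law $W(L)\,\mathsf U$.

**(Q3)** (The generalized quantum annulus of [ACSW].) Under $\mathsf U$, count an outermost loop, and let $L'$ be its generalized length. Then $(L,L')$ has density
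$$W(\ell')\,\frac{z_1(\ell'/\ell)}{\ell\ell'},\qquad z_1(u)=\frac{\sqrt u}{2\pi(1+u)}.$$

**(Q4)** [SXZ, §4.3], [LWZ, §4.2] In (Q3), restrict to loops that touch the boundary. The surface between the loop and the boundary then has law $\mathfrak n\,W(L')\,T^{-1}\mathsf U_2$, with the two ends of the chain joined. Here $\mathfrak n>0$ is a constant. The cut points of the chain are the contacts between the loop and the boundary.

**(Q5)** [ARS, §1 and §7] Cut a sample of $\mathrm{QD}$ along an independent SLE$_{8/3}$ loop of quantum length $a'$. The outer annulus has law $C(a')^{-5/2}\,\mathrm{BA}$, where $\mathrm{BA}$ is the Brownian annulus.

Under $\mathrm{BA}$, the modulus $\tau$ and the outer length $a$ have law $C\eta(2i\tau)\,d\tau\,da/a$. Given them,
$$\mathbb E\big[(a'/a)^{iy}\big]=\frac{\pi by}{\sinh\pi by}\,e^{-\pi b\tau y^2}.$$

Statements (Q3)–(Q5) are usually given for loops surrounding a point sampled from quantum area. Dividing by the enclosed area gives the forms above.

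## 3. From the lattice to the loops

Disjoint facing loops determine an annulus $A=\beta\cap\beta'$.

**Proposition 3.** The limit $p_k(\tau)$ exists and is continuous. For a counted pair of disjoint facing loops, the conditional probability of $\{N\ge k\}$ given $A$ is $p_k(\operatorname{Mod}A)$.

*Proof.* **Step 1: cuts converge.** Delete the sites adjacent to the two lattice interfaces, and let $A^\delta$ be the remaining component that separates them. By Menger's theorem and planar duality, $N_\delta(A^\delta)$ is the least number of black sites on a separating circuit in $A^\delta$. We claim that $N_\delta(A^\delta)\to N$ in probability. By passing to subsequences, we may assume that (P2) holds almost surely.

Take a separating cycle of length $r$. Its contacts are away from $\omega\cup\omega'$, and each is realized by one black site. Join these sites through white sites along the lattice loops. This gives a separating closed path in $A^\delta$ with at most $r$ black sites. Likewise, a separating loop gives a white circuit. Hence $\limsup N_\delta(A^\delta)\le N$.

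Conversely, suppose that $N_\delta(A^\delta)=r$ along a subsequence. If $r=0$, there is a separating interface, so $N=0$.

If $r\ge1$, each black site of an optimal circuit lies on one of $r$ disjoint crossings. It therefore belongs to the black cluster bordered by both interfaces. Each white segment of the circuit lies on the white side of some other interface bordering this cluster. Replace the segment by an arc of that interface.

Now pass to a limit and discard the arcs that shrink to points. We obtain a closed walk of length at most $r$ in the contact graph, avoiding $\omega$ and $\omega'$. It still winds an odd number of times between their white sides, so it contains a separating cycle. Thus $N\le r$.

**Step 2: a sandwich.** Let $q(A)$ be the conditional probability in the statement. For a fixed bounded annulus $B$, let $\overline p(B)$ and $\underline p(B)$ be the upper and lower limits of $\mathbb P[N_\delta(B)\ge k]$. Write $B_0\Subset B_1$ if $\overline{B_0}\subset B_1$ and $B_0$ separates the boundaries of $B_1$.

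Given the two interfaces, the sites of $A^\delta$ are independent and unbiased. So if $B_0\Subset A^\delta\Subset B_1$, the conditional probability of $k$ crossings of $A^\delta$ lies between the probabilities for $B_1$ and $B_0$.

Multiply by a continuous test function of the two boundaries, sum over pairs, and let $\delta\to0$. Step 1, (P2) and the tail bound in (P1) give
$$\overline p(B_1)\le q(A)\le\underline p(B_0)\quad\text{for almost every }A\text{ with }B_0\Subset A\Subset B_1.\tag{3.1}$$
By (P1) and (P3), the boundaries of $A$ are distributed as two SLE$_{8/3}$ loops restricted to be disjoint. In particular, the annuli in (3.1) have positive measure.

**Step 3: only the modulus matters.** Let $g$ be conformal near the union of $\overline{B_1}$ with one of its two complementary disks, and let $g(B_1)$ be bounded. One of the two beads, say $\beta$, lies in this union. The law of $\partial\beta$ and the CLE$_6$ inside $\beta$ are both conformally invariant. Hence $q(g(A))=q(A)$ almost everywhere, and (3.1) gives
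$$\overline p(B_1)\le\underline p(g(B_0)).\tag{3.2}$$

Any conformal map defined near the closure of an analytic annulus is a composition of two maps of this kind. To see this, glue to the annulus its own inner disk and the outer disk of its image, and uniformize the resulting sphere. Applying (3.2) twice gives
$$\overline p(B)\le\underline p(B')\quad\text{for bounded analytic annuli with }\operatorname{Mod}B>\operatorname{Mod}B'.\tag{3.3}$$

**Step 4: continuity.** Suppose that $N_\delta(A_{\tau-\varepsilon})\ge k>N_\delta(A_{\tau+\varepsilon})$. Then $A_{\tau+\varepsilon}$ contains a separating circuit with fewer than $k$ black sites, and some black crossing of $A_{\tau-\varepsilon}$ avoids it.

The circuit passes between the end of this crossing and the outer circle. This produces three half-plane arms from scale $\varepsilon$ to scale 1, with fewer than $k$ defects. Sum over the dyadic scales containing the defects, and use that the half-plane three-arm exponent is 2 [SW]. As $\delta\to0$, the probability at a given location is at most $\varepsilon^{2-o(1)}$. There are $O(1/\varepsilon)$ locations, so the total probability tends to zero with $\varepsilon$.

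Together with (3.3), this shows that $\overline p=\underline p$ is a continuous function of the modulus. Then (3.1) and Möbius invariance identify $q$. ∎

## 4. Quantum lengths and the modulus

Define $z_k$ by
$$\langle v,v'\rangle_k:=\mathsf M\Bigg[\sum_{N(\omega,\omega')\ge k}\frac{v(L)\,v'(L')}{W(L)W(L')}\Bigg]=\iint v(\ell)v'(\ell')\,z_k(\ell'/\ell)\,\frac{d\ell\,d\ell'}{\ell\ell'},\tag{4.1}$$
where the sum is over ordered pairs of facing loops. By (Q2) and (Q3), this agrees with the earlier $z_1$. The form of the density follows from scaling. We have $0\le z_k\le z_1$ and $z_k(u)=z_k(1/u)$. Put
$$Z_k(\sigma)=\int_0^\infty u^{i\sigma}z_k(u)\,\frac{du}u,\qquad\text{so that}\quad Z_1(\sigma)=\frac1{2\cosh\pi\sigma}.$$

**Proposition 4.** We have $\mathfrak n=1$, and
$$\int_0^\infty e^{-\frac{3\pi}2\sigma^2\tau}\eta(2i\tau)p_k(\tau)\,d\tau=\frac{2\sinh(3\pi\sigma/2)}{\sqrt3\,\sigma}\Big(Z_k(\sigma)-\frac1{1+2\cosh\pi\sigma}\Big).\tag{4.2}$$

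*Proof.* **Touching pairs.** Let $z_\circ$ and $Z_\circ$ be their contributions. Given $T$, the two arc lengths in (Q1) have Laplace transform $e^{-T/G(x,x')}$, where
$$G(x,x')=\int_0^\infty\frac{t^b\,dt}{(x+t)(x'+t)}=\frac\pi{\sin\pi b}\,\frac{x^b-x'^b}{x-x'}.$$
By (Q4),
$$\iint e^{-x\ell-x'\ell'}z_\circ(\ell'/\ell)\,d\ell\,d\ell'=\mathfrak n\int_0^\infty\partial_x\partial_{x'}e^{-T/G}\,\frac{dT}T=\mathfrak n\,\partial_x\partial_{x'}\log G.$$
With $x'=xe^w$,
$$xx'\,\partial_x\partial_{x'}\log G=\frac{b^2}{4\sinh^2(bw/2)}-\frac1{4\sinh^2(w/2)}.$$
Taking Fourier transforms in $w$ gives
$$|\Gamma(1+i\sigma)|^2Z_\circ(\sigma)=\mathfrak n\,\pi\sigma\big(\coth\pi\sigma-\coth(\pi\sigma/b)\big).$$
Hence $Z_\circ=\mathfrak n/(1+2\cosh\pi\sigma)$.

**Disjoint pairs.** Let $a,a'$ be the quantum lengths of $\partial\beta,\partial\beta'$. By (Q1) and (Q2), the bead $\beta$ has law $\mathrm{QD}$ weighted by $\mathbb E[W(Y_a)]=Ca^{-5/2}$. By (P1), (P3), (Q5) and Proposition 3, the annulus on the event $\{N\ge k\}$ therefore has law $C(aa')^{-5/2}p_k(\tau)\,\mathrm{BA}$.

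Given everything in $\beta$, including $L'$ and $N$, the law of $L$ is proportional to $W(\ell)\,\mathbb P[Y_a\in d\ell]$. The symmetric statement holds for $L'$. After division by $W(L)W(L')$, the pair $(L,L')$ is thus distributed as $(Y_a,Y'_{a'})$ under $Cp_k(\tau)\,\mathrm{BA}$, with independent subordinators.

We have $Y_a\overset d=a^{1/b}Y_1$ and
$$|\mathbb E\,Y_1^{i\sigma}|^2=\frac{|\Gamma(1-i\sigma/b)|^2}{|\Gamma(1-i\sigma)|^2}=\frac{\sinh\pi\sigma}{b\sinh(\pi\sigma/b)}.$$
Applying (Q5) with $y=\sigma/b$ gives
$$Z_k(\sigma)-Z_\circ(\sigma)=\frac{C_0\,\sigma}{\sinh(3\pi\sigma/2)}\int_0^\infty e^{-\frac{3\pi}2\sigma^2\tau}\eta(2i\tau)p_k(\tau)\,d\tau,\tag{4.3}$$
with $C_0$ independent of $k$.

**The constants.** Take $k=1$. As $\tau\to0$, we have $p_1(\tau)\to1$ and $\eta(2i\tau)\sim(2\tau)^{-1/2}e^{-\pi/(24\tau)}$. As $\sigma\to\infty$, the integral in (4.3) is therefore asymptotic to $e^{-\pi\sigma/2}/(\sqrt3\sigma)$. So
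$$\frac1{2\cosh\pi\sigma}-\frac{\mathfrak n}{1+2\cosh\pi\sigma}\sim\frac{2C_0}{\sqrt3}e^{-2\pi\sigma}.$$
This forces $\mathfrak n=1$ and $C_0=\sqrt3/2$. ∎

## 5. Iterating the bubble welding

In the chain of (Q1), Lebesgue measure on $[0,T]$ induces a nonatomic measure of full support on the cut points. By the law of large numbers, it is the limit of the normalized counting measures on beads of boundary length above $\varepsilon$.

This description involves only the small beads between the two strands near a contact. It therefore defines a single measure $\mathfrak m$ on all contacts. Indeed, a self-contact lies on the chain between two typical boundary points, and a contact between two loops lies on the chain of (Q4). Since there are no triple points, cutting along finitely many other loops does not change $\mathfrak m$.

The measure $\mathfrak m$ is finite on the contacts between two given loops. It is also finite on those self-contacts of a loop that cut it into two arcs of length bounded below.

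**Lemma 5.**

1. Under $\mathsf U$, choose a self-contact of the boundary from $\mathfrak m$, cut there, and count both orderings of the pieces. The result has law $\mathsf U_1\times\mathsf U_1$.
2. Under $\mathsf U$, count an outermost loop and choose one of its contacts with the boundary from $\mathfrak m$. Remove the white side of the loop and cut at the contact. The result has law $W(L')\,\mathsf U_2$, where $L'$ is the length of the arc formed by the loop.

*Proof.* For (1), mark a boundary point on each piece. The contact is then a cut point of the chain between these marks, chosen from Lebesgue measure on $[0,T]$. The Poisson description gives $\mathsf U_2\times\mathsf U_2$. Now remove the two marks.

For (2), choosing the contact cancels the factor $T^{-1}$ in (Q4). The Poisson process on a circle is rotation invariant, and $\mathfrak n=1$. The beads carry independent copies of CLE$_6$ by (P1). ∎

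Part (2) is the forested form of Wu's bubble welding, with weight $\gamma^2-2$. Its output is again a generalized disk, so it can be iterated.

Give each loop of length $L$ an independent *label* $x>0$ with density $x^be^{-xL}/W(L)$. Let $\mathsf U[x_1,\dots,x_n]$ be $\mathsf U_n$ weighted by $e^{-\sum x_i\ell_i}$. Its mass is
$$\int_0^\infty\frac{t^b\,dt}{(x_1+t)\cdots(x_n+t)},\tag{5.1}$$
which is finite for $n\ge2$.

**Proposition 6.** Let $\mathfrak g$ be a finite connected planar map, rooted at an oriented edge. Under $\mathsf M$, consider the embeddings of $\mathfrak g$ in a gasket. Count distinct loops for its vertices, and choose its edges from $\mathfrak m$. Then the labels and the surfaces in the faces have joint law
$$\prod_{\text{vertices }v}x_v^b\,dx_v\ \prod_{\text{faces }F}\mathsf U[\text{labels of the corners of }F].$$

*Proof.* Start with the root vertex. By (Q2), its label and its black side have law $x^b\,dx\cdot e^{-xL}\,\mathsf U$.

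Add the edges one at a time, beginning with the root edge and keeping the map connected. An edge between existing vertices is a self-contact of the boundary of one face, so Lemma 5(1) applies. An edge to a new vertex is covered by Lemma 5(2). The new label turns $W(L')$ into $x'^be^{-x'L'}dx'$.

The existing marks on a face are distributed according to boundary length, which cutting preserves. The exponential weights factor over arcs. Each step therefore preserves the product form. ∎

## 6. Short cuts and orthogonal projection

Fix a compact interval $I\subset(0,\infty)$ and $\lambda>0$. Let $\mathcal G$ be the graph whose vertices are the loops with labels in $I$. Its edges are the points of a Poisson process of intensity $\lambda\mathfrak m$ on the contacts between these loops. In this section, cycles are cycles of $\mathcal G$. By Mecke's formula, Proposition 6 counts submaps of $\mathcal G$, with an additional factor $\lambda$ per edge.

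Each gasket contains finitely many vertices of $\mathcal G$. Indeed, given one of its loops, of length $\ell$, (Q3) shows that the expected number of other vertices is a multiple of
$$\int_0^\infty\int_I\frac{z_1(\ell'/\ell)}{\ell'}\,x^be^{-x\ell'}\,dx\,d\ell'<\infty.$$

### 6.1 Holes

A *hole of degree $r\ge1$* is a cycle of length $r$ together with one of its two faces, called its *interior*. A *hole of degree 0* is any loop, and its interior is that vertex itself.

Two holes in one gasket are *compatible* if their interiors are disjoint and neither interior meets the cycle of the other. A cycle *separates* them if it avoids both interiors and has them in different faces. Let $d(h,h')\in\{1,2,\dots,\infty\}$ be the least length of a separating cycle. If either hole has degree $r\ge1$, then $d\le r$.

A *weight* is a pair $u=(v,\varphi)$ of real functions. Here $v\in C_c(0,\infty)$, and $\varphi$ is bounded, cyclically invariant, and supported on words of length less than $k$ with letters in $I$. Set
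$$u(h)=\begin{cases}v(L)/W(L)&\text{in degree }0,\\[2pt] \lambda^{-r}\,\varphi(x)\,(x_1\cdots x_r)^{-b}\,\chi(h)&\text{in degree }r\ge1,\end{cases}$$
where $x$ lists the labels along the cycle. The factor $\chi(h)$ is the indicator that the interior surface has boundary length in $[1,2]$, divided by the $\mathsf U[x]$-mass of that event. Its only purpose is to make the interior integrate to 1.

Define
$$\mathcal C(u,u')=\mathsf M\Big[\sum_{h,h'\text{ compatible}}u(h)\,u'(h')\Big].$$
We read the labels of $h$ with its interior on the left, and those of $h'$ with its interior on the right.

Let $w_x$ be the convolution of the functions $\ell\mapsto e^{-x_i\ell}$ on $(0,\infty)$. Put
$$v_\varphi(\ell)=\sum_r\frac1r\int_{(0,\infty)^r}\varphi(x)\,\ell\,w_x(\ell)\,dx,$$
$$\mathcal E_\lambda(\varphi,\varphi')=\sum_j\frac1j\int\Phi_j[\varphi]\,\Phi_j[\varphi']\prod_{i=1}^j\frac{dx_i}{x_i^b}\Big(\frac{t_i^b\,dt_i}{(x_i+t_i)(x_{i+1}+t_i)}+\frac{\delta_\infty(dt_i)}\lambda\Big).$$
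At $t_i=\infty$, only the terms with $n_i=0$ are kept in (1.2).

**Lemma 7.** We have
$$\mathcal C(u,u')=\langle v+v_\varphi,\,v'+v_{\varphi'}\rangle_1+\mathcal E_\lambda(\varphi,\varphi').\tag{6.1}$$
In particular, $\mathcal C$ is symmetric and positive semidefinite. The defining sum converges absolutely, and for some $K_u<\infty$,
$$\mathcal C\big(|u|,(0,|\varphi'|)\big)\le K_u\|\varphi'\|_{L^1}.\tag{6.2}$$

*Proof.* We may assume that the weights are nonnegative.

First consider pairs with no common vertex. By Proposition 6, the exterior of a hole of degree $r$ has law $\mathsf U[x]$. After forgetting its marks, this is $Lw_x(L)\,\mathsf U$. The cycle has $r$ possible roots. Summing over holes with weight $(0,\varphi)$ therefore gives an exterior of law $v_\varphi(L)\,\mathsf U$.

By (Q2), this is also the law of the exterior of a degree 0 hole with weight $v_\varphi$. The sum over the other hole depends only on this exterior. We may thus replace first one hole and then the other by a hole of degree 0. Now (4.1) gives the first term of (6.1).

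Next suppose that the two cycles share exactly $j\ge1$ vertices, with labels $x_1,\dots,x_j$. Since the interiors are disjoint disks, these vertices occur in the same cyclic order on both cycles. Between the $i$-th and the next common vertex, the cycles carry words $y^i$ and $y'^i$. There are two possibilities for these two paths.

- They bound a face. By (5.1), its mass is
$$\int_0^\infty\frac{t_i^b\,dt_i}{(x_i+t_i)(x_{i+1}+t_i)}\prod_{y\in y^i}\frac1{y+t_i}\prod_{y\in y'^i}\frac1{y+t_i}.$$
- They are the same single edge. This edge contributes one factor $\lambda$ instead of two, which gives the atom at infinity.

Root the union of the cycles at one of the $j$ common vertices and apply Proposition 6. The interiors integrate to 1. Summing over the words gives the $j$-th term of $\mathcal E_\lambda$.

Finally, the face masses are bounded for labels in $I$, the function $z_1$ is bounded, and $\int w_x=\prod x_i^{-1}$. This gives finiteness and (6.2). ∎

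### 6.2 The nearest shortest cycle

Let a cycle $c$ of length $r$ separate $h$ from $h'$. Its *near* face contains the interior of $h$, and its *far* face contains that of $h'$. Regard both faces as holes.

Call $c$ *strict for $h$* if it is the only cycle of length at most $r$ separating $h$ from the far face. Call $c$ *tight for $h'$* if no cycle of length less than $r$ separates the near face from $h'$.

**Lemma 8.** For finite $r$, we have $d(h,h')=r$ if and only if some separating cycle of length $r$ is strict for $h$ and tight for $h'$. That cycle is unique.

*Proof.* Let $c,c'$ be separating cycles. Draw them together with the two holes, and let $S,S'$ be the sets of faces on their near sides. Write $\partial$ for the set of boundary edges. Then
$$|\partial(S\cap S')|+|\partial(S\cup S')|\le|c|+|c'|.\tag{6.3}$$
Each edge set on the left separates the two interiors, so it contains a separating cycle.

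Suppose that $d(h,h')=r$. There are finitely many separating cycles. Indeed, the gasket has finitely many vertices and finitely many edges between distinct vertices, and a self-contact cutting off a sufficiently short arc cannot enclose a hole.

By (6.3), the near sides of the shortest separating cycles are closed under intersection. The cycle with the smallest near side is strict and tight.

Conversely, let $c$ be strict and tight, of length $r$, and let $c'$ be a separating cycle with $|c'|\le r$. Tightness gives $|\partial(S\cup S')|\ge r$. So (6.3) gives $|\partial(S\cap S')|\le|c'|\le r$. Strictness now forces $\partial(S\cap S')=c$. Thus $|c'|=r$ and $S\subset S'$. This proves that $d=r$ and that $c$ is unique. ∎

### 6.3 The projection

Let $\mathcal E$ be $\mathcal E_\lambda$ without the atoms at infinity.

**Proposition 9.** For real $v\in C_c(0,\infty)$,
$$\langle v,v\rangle_k=\inf_\varphi\big\{\langle v+v_\varphi,\,v+v_\varphi\rangle_1+\mathcal E(\varphi,\varphi)\big\}.\tag{6.4}$$
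The infimum is over bounded, compactly supported, cyclically invariant functions on words of length less than $k$.

*Proof.* Keep $I$ and $\lambda$ fixed. Let $\mathcal C_r$ and $\mathcal C_{\ge k}$ be the parts of $\mathcal C$ coming from pairs with $d=r$ and $d\ge k$.

In $\mathcal C_r$, sum first over the unique cycle $c$ of Lemma 8. Given its labels $x$, its two faces carry a product measure, by Proposition 6. Strictness depends only on the near face, and tightness only on the far face. Holes on opposite sides of $c$ are automatically compatible. Hence
$$\mathcal C_r(u,u')=\frac{\lambda^r}r\int_{I^r}\mathcal A_ru(x)\;\mathcal B_ru'(x)\prod_ix_i^b\,dx_i.\tag{6.5}$$
Here $\mathcal A_ru(x)$ is the integral, over the near face, of the sum of $u(h)$ over the holes $h$ for which $c$ is strict. The function $\mathcal B_ru'$ is defined in the same way from the far face and tightness.

The function $\mathcal A_ru$ is cyclically invariant. It is essentially bounded: drop the strictness condition and apply (6.2).

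The operators $\mathcal A_r$ are triangular. If $1\le\deg h\le r$, then the cycle of $h$ is itself a separating cycle of length at most $r$. So $c$ is strict for such an $h$ exactly when $h$ is the near face of $c$. Writing $\varphi_r$ for the restriction of $\varphi$ to words of length $r$, we get
$$\mathcal A_r(v,\varphi)=\lambda^{-r}(x_1\cdots x_r)^{-b}\varphi_r+\big(\text{a bounded function depending only on }v,\varphi_{r+1},\dots,\varphi_{k-1}\big).$$
We can therefore choose $\varphi^*_{k-1},\dots,\varphi^*_1$ in turn so that $u^*=(v,\varphi^*)$ satisfies $\mathcal A_ru^*=0$ for all $r<k$.

By (6.5), $\mathcal C_r(u^*,\cdot)=0$ for $r<k$. Only pairs of degree 0 holes contribute to $\mathcal C_{\ge k}$. Hence, for every $\varphi$,
$$\mathcal C\big(u^*,(0,\varphi)\big)=0,\qquad\mathcal C(u^*,u^*)=\mathcal C_{\ge k}\big((v,0),(v,0)\big).$$
Since $\mathcal C$ is symmetric and positive semidefinite, it follows that
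$$\mathcal C_{\ge k}\big((v,0),(v,0)\big)=\min_\varphi\big\{\langle v+v_\varphi,v+v_\varphi\rangle_1+\mathcal E_\lambda(\varphi,\varphi)\big\},\tag{6.6}$$
where the letters are restricted to $I$.

Now let $I\uparrow(0,\infty)$ and $\lambda\uparrow\infty$, with the graphs $\mathcal G$ increasing. Any separating cycle in the full contact graph eventually has all its labels in $I$. It remains separating when its contacts are moved slightly along the same strands. As $\mathfrak m$ has full support, $\mathcal G$ eventually contains such a perturbed cycle.

Thus $d(\omega,\omega')$ decreases to $N(\omega,\omega')$. By dominated convergence, the left side of (6.6) tends to $\langle v,v\rangle_k$. For each $\varphi$ we have $\mathcal E_\lambda(\varphi,\varphi)\downarrow\mathcal E(\varphi,\varphi)$, so the right side decreases to the infimum in (6.4). ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Separating real and imaginary parts extends (6.4) to complex $v$ and $\varphi$, with Hermitian forms. Put
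$$\hat v(\sigma)=\int_0^\infty v(\ell)\,\ell^{-i\sigma}\frac{d\ell}\ell,\qquad\varphi^\sigma(x)=\int_0^\infty\varphi(sx)\,s^{i\sigma}\frac{ds}s.$$
Then $\varphi^\sigma\in\mathcal T_k(\sigma)$. Every $\psi\in\mathcal T_k(\sigma)$ arises in this way: take $\varphi(x)=\psi(x)\,\theta(\sum x_i)$, with $\theta\in C_c(0,\infty)$ and $\int\theta(s)\,ds/s=1$.

The maps $\Phi_j$ commute with dilations, and the measures in $\mathcal E$ are dilation invariant. Plancherel's theorem in the scale variable $t_1$ gives
$$\mathcal E(\varphi,\varphi)=\frac1{2\pi}\int_{\mathbb R}E(\varphi^\sigma)\,d\sigma.$$
The integrand is finite and continuous, by dominated convergence. Indeed, $\Phi_j[\varphi^\sigma]$ is bounded uniformly in $\sigma$ and vanishes unless the ratios $x_i/x_1$ lie in a compact set. That region has finite measure modulo dilations, by (5.1).

The Laplace transform of $\ell w_x(\ell)$ is $-\partial_t\prod(x_i+t)^{-1}$. By cyclic invariance,
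$$\int_0^\infty e^{-t\ell}v_\varphi(\ell)\,d\ell=\int_0^\infty\frac{\Phi_1[\varphi](x;t)}{(x+t)^2}\,dx.$$
Integrating against $t^{i\sigma}dt$ gives $\Gamma(1+i\sigma)\,\hat v_\varphi(\sigma)=\Lambda(\varphi^\sigma)$. So (6.4) reads
$$\int Z_k|\hat v|^2\,d\sigma=\inf_\varphi\int J_\sigma\big(\hat v(\sigma),\varphi^\sigma\big)\,d\sigma,\tag{7.1}$$
where
$$J_\sigma(\zeta,\psi)=Z_1(\sigma)\Big|\zeta+\frac{\Lambda(\psi)}{\Gamma(1+i\sigma)}\Big|^2+E(\psi).$$
Optimize first over scalar multiples of $\psi$, and use $|\Gamma(1+i\sigma)|^2=\pi\sigma/\sinh\pi\sigma$. This gives
$$\inf_{\psi\in\mathcal T_k(\sigma)}J_\sigma(\zeta,\psi)=D(\sigma)|\zeta|^2,\qquad D(\sigma)=\frac1{2\cosh\pi\sigma+R_k(\sigma)}.$$

By (7.1), $\int(Z_k-D)|\hat v|^2\ge0$ for every $v$. Both $Z_k$ and $D$ are bounded, and the functions $\hat v$ are dense in $L^2$. Hence $Z_k\ge D$ almost everywhere.

For the reverse inequality, fix $v$ and $\varphi$, and let $\rho\in C_c(0,\infty)$. Averaging dilations against $\rho$ produces an admissible pair with transforms $\hat\rho\,\hat v$ and $\hat\rho\,\varphi^\sigma$. So (7.1) gives
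$$\int|\hat\rho|^2\Big(J_\sigma(\hat v,\varphi^\sigma)-Z_k|\hat v|^2\Big)\,d\sigma\ge0.$$
The bracket is continuous and integrable. Letting $|\hat\rho|^2$ approximate a point mass shows that it is nonnegative at every $\sigma$. Optimizing over $\varphi$ gives $Z_k\le D$ everywhere.

Thus $Z_k=D$ almost everywhere. By (4.2), $Z_k>0$, so $R_k$ is finite. Substituting in (4.2) and using $\sinh(3\pi\sigma/2)=\sinh(\pi\sigma/2)(1+2\cosh\pi\sigma)$ proves (1.3). ∎

**Proof of Corollary 2.** Define $s_k=\frac13\sqrt{12\xi_k+1}$ and
$$F(s)=\int_0^\infty e^{\frac{3\pi}2s^2\tau}\,\eta(2i\tau)\,p_k(\tau)\,d\tau.$$
Since $\eta(2i\tau)\sim e^{-\pi\tau/6}$ as $\tau\to\infty$, the function $F$ is holomorphic for $|\operatorname{Re}s|<s_k$.

Independence in disjoint annuli gives $p_k(n\tau)\le p_k(\tau)^n$, and hence $p_k(\tau)\ge e^{-2\pi\xi_k\tau}$. So $F(s)\to\infty$ as $s\uparrow s_k$.

Solving (1.3) for $R_k$ gives
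$$2\cos\pi s+R_k(is)=\frac{2\sin(3\pi s/2)}{2\sin(\pi s/2)+\sqrt3\,s\,F(s)}.$$
This is the required meromorphic continuation. Its zeros in $(0,s_k)$ lie in $\frac23\mathbb Z$, and it tends to 0 as $s\uparrow s_k$. Finally, (1.1) gives $k/3<s_k<(k+1)/3$, so $s_k\notin\frac23\mathbb Z$. ∎
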